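\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmq}[thm]{Remark}
\newtheorem{assum}[thm]{Assumptions}
\newcommand{\R}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sR}{\mathsf R}
\newcommand{\cN}{\mathcal N}

\begin{document}
\title{On the Schr\"odinger equation in Sina\"i billiards\\ over logarithmic times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a flat torus with strictly convex obstacles and finite horizon, we show that the semi-classical Strichartz estimates hold without loss on time intervals of length $|\log h|$. This covers every dimension and every non-endpoint admissible pair, with no condition on glancing rays. The loss of $1/q$ derivatives for the classical equation is thereby reduced by a factor $(\log)^{1/q}$. For arbitrary horizon we gain a smaller power of the logarithm, and we show that the lossless estimate can fail in every dimension $n\ge3$.
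\end{abstract}

\section{Introduction}
Let $S$ be a compact Riemannian manifold of dimension $n\ge2$, let $\Delta_D$ be its Laplacian (with Dirichlet condition if $\partial S\ne\emptyset$), and let $\Psi\in C_0^\infty((0,\infty))$. For $0<h\le1/2$ consider the semi-classical Schr\"odinger equation
\begin{equation}\label{eq}
ih\partial_tu+h^2\Delta_Du=0,\qquad u(0)=\Psi(-h^2\Delta_D)u_0 .
\end{equation}
A pair $(q,r)$ is admissible if $2/q+n/r=n/2$, $q\ge2$ and $r<\infty$. We ask for which $T=T(h)$ the estimate
\begin{equation}\label{str}
\|u\|_{L^q((-T,T),L^r(S))}\le Ch^{-1/q}\|u(0)\|_{L^2(S)}
\end{equation}
holds with $C$ independent of $h$.

Without boundary, Burq, G\'erard and Tzvetkov \cite{BGT} proved \eqref{str} for $T=1$. For the classical equation this gives Strichartz estimates with a loss of $1/q$ derivatives. In nonpositive curvature Huang and Sogge \cite{HS}, following \cite{BHS}, reached $T=|\log h|$; see \cite{HQ} for the inhomogeneous equation. For a general boundary, scale-invariant estimates in a restricted range are proved in \cite{BSS}. When the boundary is strictly concave, Ivanovici \cite{I} proved \eqref{str} for $T=1$ and all $q>2$, building on the work of Smith and Sogge \cite{SS} on waves. Her example of such a manifold is the Sina\"i billiard.

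Logarithmic times have also been reached near hyperbolic trapped sets: by Burq, Guillarmou and Hassell \cite{BGH}, and by Lafontaine \cite{L} outside several convex obstacles under Ikawa's conditions. There the trapped rays never graze an obstacle. In a Sina\"i billiard a ray may graze again and again. Moreover, the free dispersive estimate already fails outside one ball when $n\ge4$ \cite{IL}. We are not aware of an earlier improvement of the time interval in \cite{I} for these billiards.

\begin{assum}\label{as}
The manifold $S$ is a flat torus of dimension $n\ge2$ with finitely many obstacles removed. Its lift is $\Omega=\R^n\setminus\bigcup\Theta_j$, where the $\Theta_j$ are disjoint compact convex bodies with smooth boundary and positive principal curvatures. We say that $S$ has \emph{finite horizon} if every straight line meets the interior of some $\Theta_j$.
\end{assum}

For example, discs of radius in $(\sqrt3/4,1/2)$ centred on the unit triangular lattice give finite horizon. Our main result is the following.

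\begin{thm}\label{main}
Let $S$ satisfy Assumptions \ref{as} and let $(q,r)$ be admissible with $2<q<\infty$.
\begin{enumerate}
\item If $S$ has finite horizon, then \eqref{str} holds with $T=|\log h|$.
\item There is $\kappa=\kappa(n,q)>0$ such that, whatever the horizon, for $1\le T\le|\log h|$,
\[
\|u\|_{L^q((-T,T),L^r(S))}\le C\,T^{(1-\kappa)/q}h^{-1/q}\|u(0)\|_{L^2(S)} .
\]
\end{enumerate}
\end{thm}

Iterating the estimate of \cite{I} gives the factor $T^{1/q}$.

\begin{cor}\label{cor}
In the same setting, with $\kappa=1$ in the case of finite horizon,
\[
\|e^{it\Delta_D}u_0\|_{L^q((0,1),L^r(S))}\le C\big\|(1-\Delta_D)^{\frac1{2q}}\big(\log(2-\Delta_D)\big)^{-\frac\kappa q}u_0\big\|_{L^2(S)} .
\]
\end{cor}

In view of \cite{HS}, one would expect the first part of Theorem \ref{main} to hold in every Sina\"i billiard. This is false, even for one ball in the cubic torus and for arbitrarily slowly growing $T(h)$.

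\begin{thm}\label{counter}
Let $n\ge3$, let $S$ be $\R^n/\mathbb Z^n$ minus a ball of radius $\sqrt2/4$, and let $\Psi(1)\neq0$. Let $(q,r)$ be admissible with $q<\infty$, and let $C(h,T)$ be the best constant in \eqref{str}. For every $\varepsilon>0$ and all large $T$,
\[
\liminf_{h\to0}C(h,T)\ge T^{\frac1{3nq}-\varepsilon}.
\]
\end{thm}

\begin{rmq}
We do not treat the endpoint $q=2$, curved metrics or Neumann conditions. We also do not determine the best $\kappa$ for infinite horizon; it could be $1$ when $n=2$.
\end{rmq}

The proof of Theorem \ref{main} uses no dispersive estimate in $S$. In Section \ref{s2} we show that a solution which nearly saturates the unit time estimate of \cite{I} correlates with a wave packet of size at most $\sqrt h$. This uses a quadratic variation bound in the spirit of Koch and Tataru \cite{KT}. The boundary estimates behind it are proved in the Appendix; they belong to the circle of ideas of Tataru \cite{T} and Blair \cite{B}.

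In Section \ref{s3} we follow a packet for a logarithmic time. A wave that has spread out stays spread out, by a quantum version of Sina\"i's dispersing wave fronts \cite{Si}. On a packet that has not yet spread out, a grazing obstacle acts as a knife edge, as in the physical theory of penumbra diffraction \cite{PSSU}. A knife edge has norm $1+O(s^2)$ on $\dot H^s$, while a true reflection gains a factor $1-cs$. For small $s$ the reflections win, much as in the Combes--Thomas argument \cite{CT}. Without reflections, a row of knife edges guides the packet, as in the resonator of Fox and Li \cite{FL}, and this gives Theorem \ref{counter}. The proofs are completed in Section \ref{s4}.

\section{Concentration for the semi-classical equation on a unit time interval}\label{s2}

\subsection{Notation}
We rescale time and put $U(t)=e^{ith\Delta_D/2}$, $U_0(t)=e^{ith\Delta/2}$ on $\R^n$, and $\Psi_h=\Psi(-h^2\Delta_D)$. Fix $0<\alpha<\beta$ with $\supp\Psi\subset(9\alpha^2,\beta^2/9)$. Fix $\psi\in C_0^\infty(\{2\alpha<|\xi|<\beta/2\})$ equal to $1$ near $\{3\alpha\le|\xi|\le\beta/3\}$. We may assume that $h$ is small.

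Near an obstacle $\Theta$, we write $\Sigma=\partial\Theta$, $d$ for the signed distance to $\Sigma$ (a convex function), $\nu=\nabla d$, and $\mathcal K>0$ for the shape operator. By strict convexity, a line or billiard ray with speed in $[\alpha,\beta]$ spends a time $O(\sqrt\lambda)$ per unit time within distance $\lambda$ of $\partial\Omega$. Functions supported in a small ball are regarded as functions on $S$ by restriction and projection. Unmarked norms are $L^2$ norms, and
\[
\|f\|_{(s)}=\|\la\sqrt hD\ra^sf\|,\qquad m_\lambda(f)=\sup_x\|f\|_{L^2(B(x,\lambda))},\qquad m=m_{\sqrt h}.
\]

We use two groups of standard facts. The first follows by writing $U(t)\Psi_h$ as a superposition of wave propagators. Let $|t|\le1$ and $\varepsilon>0$. Then $U(t)\Psi_hf=O(h^\infty)\|f\|$ at distance $\ge\beta|t|/2+h^{1-\varepsilon}$ from $\supp f$. Also $\Psi_hf=\Psi(-h^2\Delta)f+O(h^\infty)\|f\|$ if $\supp f\subset\Omega$ is at distance $\ge h^{1-\varepsilon}$ from $\partial\Omega$.

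Secondly, indicators of half-spaces are bounded multipliers on $H^s$ and $\dot H^s$ for $|s|\le1/4$, and for $0\le s\le1/4$,
\begin{equation}\label{sob}
\|f\|_{L^2(E)}\lesssim|E|^{s/n}\|f\|_{\dot H^s},\qquad \|f\|_{L^2(|x_1|\le\lambda)}\lesssim\lambda^s\|f\|_{\dot H^s}.
\end{equation}

Fix $\varphi_0\in C_0^\infty(B(0,1))$ with $\varphi_0\ge0$ and $\int\varphi_0=1$.
\begin{dfn}\label{packet}
A \emph{packet} of size $R\in(0,\sqrt h]$ is a function
\[
\varphi(x)=R^{-n/2}\varphi_0((x-x_0)/R)\,e^{ix\cdot\xi_0/h}.
\]
If $R\ge h^{0.51}$, we require in addition that $x_0\in\Omega$, $\dist(x_0,\partial\Omega)\ge(R^2/h)^2$ and $2\alpha\le|\xi_0|\le\beta/2$.
\end{dfn}

\begin{prop}\label{conc}
Let $(q,r)$ be admissible with $2<q<\infty$. There are $\vartheta,c>0$, depending only on $n$ and $q$, such that for every unit interval $I$ and $\|f\|\le1$,
\[
h^{1/q}\|U(t)\Psi_hf\|_{L^q(I,L^r(S))}\lesssim\Big(h^c+\sup_{t\in I,\ \varphi\text{ packet}}|\la U(t)\Psi_hf,\varphi\ra|\Big)^\vartheta .
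\]
\end{prop}

\subsection{Comparison with the free flow}
Take $I=[0,1]$. Lift $u=U(t)\Psi_hf$ to $\Omega$ and extend it by zero. Set $y=\zeta(t)\chi(x)u$, where $\chi\in C_0^\infty(\R^n)$ equals $1$ on a fundamental domain, and $\zeta$ is a Schwartz function with $\hat\zeta\in C_0^\infty$ and $|\zeta|\ge1$ on $I$. Then
\begin{equation}\label{eqy}
(2ih\partial_t+h^2\Delta)y=h(G+g\,\delta_{\partial\Omega}),\qquad g=h\partial_\nu y,\qquad\|G\|_{L^2(\R^{1+n})}\lesssim1 .
\end{equation}
The spectrum of $y$ with respect to $2ih\partial_t$ lies in $[9\alpha^2,\beta^2/9]$.

\begin{lemma}\label{free}
For $0<\eta<1$, $I$ is a union of $O(\eta^{-4})$ intervals on each of which $\|y(t)-U_0(t-s)y(s)\|\le\eta$ for all $s,t$. Moreover $e=(1-\psi(hD))y$ satisfies $\|e\|_{L^2(\R^{1+n})}\lesssim h^{1/2}$.
\end{lemma}
\begin{proof}
On $L^2(\R\times\Sigma)$ let $\mathcal W=((2ih\partial_t+h^2\Delta_\Sigma)^2+h^{4/3})^{1/2}$. Proposition \ref{trace} in the Appendix gives
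\begin{equation}\label{tr}
\|g\|+\|\mathcal W^{-1/4}g\|\lesssim1,\qquad
\big\|\mathcal W^{1/4}\big(U_0(t)\psi(hD)f'\big)|_{\R\times\Sigma}\big\|\lesssim\|f'\| .
\end{equation}
For disjoint intervals $I_k$ one has $\|\sum1_{I_k}w_k\|_{\dot H^{1/4}(\R)}^2\lesssim\sum\|w_k\|_{\dot H^{1/4}}^2$. Indeed, in the Gagliardo seminorm the pairs of points not lying in a common $I_k$ contribute at most $C\sum\int|w_k|^2\dist(t,\partial I_k)^{-1/2}dt$, and Hardy's inequality applies. Expanding in eigenfunctions of $\Delta_\Sigma$ and modulating in time, we get the same inequality for the norm $\|\mathcal W^{1/4}\cdot\|$.

Now pair \eqref{eqy} with $\sum1_{I_k}(t)U_0(t)\psi(hD)f_k$, where $I_k=[s_k,t_k)\subset I$ are disjoint. By \eqref{tr} and duality,
\[
\sum_k\big\|\psi(hD)\big(U_0(-t_k)y(t_k)-U_0(-s_k)y(s_k)\big)\big\|^2\lesssim1 .
\]
A stopping time argument then gives the required partition for $\psi(hD)y$, with $O(\eta^{-2})$ intervals.

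The operator in \eqref{eqy} is elliptic on the space-time spectrum of $e$, and $\|\la hD\ra^{-1}(g\delta_{\partial\Omega})\|\lesssim h^{-1/2}\|g\|$. Hence $\|e\|+h\|\partial_te\|\lesssim h^{1/2}$ in $L^2(\R^{1+n})$, and so
\[
\sum_k\sup_{kh\le t\le(k+1)h}\|e(t)\|^2\lesssim1 .
\]
Thus $\|e(t)\|\le\eta/4$ outside $O(\eta^{-2})$ intervals of length $h$. Cut each of these into $O(\eta^{-2})$ pieces. On the pieces use $\|y(t)-U_0(t-s)y(s)\|\lesssim(|t-s|/h)^{1/2}$, which follows from $\|h\partial_ty(t)\|+\|h\nabla y(t)\|\lesssim1$.
\end{proof}

\subsection{Proof of Proposition \ref{conc}}
We use the estimate \eqref{str} for $T=1$ and $q>2$ from \cite{I}. We also use the refined Strichartz inequality in $\R^n$ (\cite{BV}, \cite[Section 4.4]{KV}): for some $\vartheta_0>0$,
\[
\|e^{it\Delta}f\|_{L^{2(n+2)/n}_{t,x}}\lesssim\|f\|^{1-\vartheta_0}\Big(\sup_Q|Q|^{-1/2}\|e^{it\Delta}1_Q(D)f\|_{L^\infty_{t,x}}\Big)^{\vartheta_0},
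\]
where $Q$ runs over cubes. By interpolation it holds for our $(q,r)$, with another exponent. The indicator of the unit cube is within $\varepsilon$ in $L^2$ of a superposition of Gaussian coherent states of total mass $\varepsilon^{-C}$. So, changing the exponent again, the supremum may be replaced by the largest correlation of $f$ with a normalized Gaussian, translated, modulated, dilated and freely evolved.

Subtracting such Gaussians one at a time, we can write any free solution $z$ with $\|z(0)\|\lesssim1$ as
\begin{equation}\label{greedy}
z=\sum_{j\le N}c_jz_j+z',\qquad N\lesssim\gamma^{-C},\quad|c_j|\lesssim1,\quad h^{1/q}\|z'\|_{L^qL^r}\le\gamma ,
\end{equation}
for any $0<\gamma<1$. Here $z_j(t)$ is a normalized Gaussian with centre $x_j(t)=x_j+(t-t_j)\xi_j$ and width $R_j(t)=(R_j^2+h^2(t-t_j)^2/R_j^2)^{1/2}$.

Let $\delta\lesssim1$ be the left side in the proposition. We may assume $\delta\ge h^{c'}$ with $c'$ small, and we must find a correlation $\gtrsim\delta^C$. Call a quantity \emph{controlled} if it is $O(\delta^{-C})$. The numbers $K_i$ below are chosen successively and are controlled. We take $c'$ so small that all controlled quantities that occur are at most $h^{-1/100}$.

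\emph{Concentration on a set.} Define $R_t$ by $\|y(t)\|_{L^r}=R_t^{-2/q}$ and put $d\mu=hR_t^{-2}dt$, so that $\mu(I)\simeq\delta^q$. Apply \cite{I} with an admissible pair $(q_1,r_1)$, $2<q_1<q$. On a set $E$ with $\mu(E)\ge\mu(I)/2$ we get $\|y(t)\|_{L^{r_1}}^{q_1}\lesssim\delta^{-q}R_t^{-2}$.

Let $S_t=\{|y(t)|\ge cR_t^{-n/2}\}$. Since $\|y(t)\|\lesssim1$, we have $|S_t|\lesssim R_t^n$, and for small $c$ the set $S_t$ carries half of $\int|y(t)|^r$. H\"older's inequality between $L^2(S_t)$ and $L^{r_1}$ gives $\|y(t)\|_{L^2(S_t)}\ge1/K_0$ for $t\in E$.

\emph{Concentration in a moving ball.} By Lemma \ref{free} we may shrink $E$, keeping $1/\mu(E)$ controlled, so that $y$ is within $1/(8K_0)$ of one free solution $z$ on $E$. Apply \eqref{greedy}. By H\"older's inequality $\int\|z'(t)\|_{L^2(S_t)}^qd\mu\lesssim\gamma^q$. So for a suitable controlled $1/\gamma$ we have $\|z'(t)\|_{L^2(S_t)}\le1/(8K_0)$ on half of $E$.

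The terms with $R_j(t)>K_1R_t$ contribute $O(NK_1^{-n/2})\le1/(8K_0)$ in $L^2(S_t)$. The times at which $K_2R_j<R_j(t)\le K_1R_t$ for some $j$ have $\mu$-measure $O(NK_1^2/K_2)$, and we discard them. The remaining terms satisfy $R_j\le K_1R_t$. Up to a total error $1/(8K_0)$, they are supported in the balls $B(x_j(t),K_3R_j)$. Hence $y(t)$ has norm at least $1/(2K_0)$ on the union of these balls.

Pigeonholing in $j$, and using $h\,dt=R_t^2d\mu$, we find one index $j$ and a set $E'$ such that, with $R=R_j$ and $B_t=B(x_j(t),K_3R)$,
\[
h|E'|\ge R^2/K_4,\qquad\|y(t)\|_{L^2(B_t)}\ge1/K_4\quad(t\in E').
\]

\emph{Concentration in frequency.} Apply Lemma \ref{free} again and shrink $E'$ by a controlled factor, so that $y$ is within $1/(8K_4)$ of a new free solution $z$ on $E'$. Let $R'=R/K_5$ and $M=\hat\varphi_0(R'(D-\xi_j/h))$, where $\hat\varphi_0(0)=1$. Since $|1-\hat\varphi_0(\xi)|\lesssim|\xi|^{1/2}$, the local smoothing estimate in the moving frame gives
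\[
h\int\|(1-M)z(t)\|_{L^2(B_t)}^2dt\lesssim K_3RR' .
\]
For $K_5$ large we deduce that $\|My(t)\|_{L^2(B_t)}\ge1/(4K_4)$ on a set $E''$ with $|E''|\ge C'R'^2/h$, where $C'$ is as large as we wish. In particular $R'\le\sqrt h$. For each $t\in E''$ there is then a point $x_0\in B_t$ at which $R'^{n/2}|My(t,x_0)|\gtrsim\delta^C$. This quantity is $|\la y(t),\varphi\ra|$, with $\varphi$ of size $R'$, centre $x_0$ and frequency $\xi_j$.

It remains to check Definition \ref{packet} when $R'\ge h^{0.51}$. Then $|E''|\ge h^{0.02}$, so $\|e(t)\|\le h^{1/4}$ for some $t\in E''$. This forces $2\alpha\le|\xi_j|\le\beta/2$. The line $x_j(t)$ therefore spends a time $O(R'^2/h)$ within $2(R'^2/h)^2$ of $\partial\Omega$, and we choose $t\in E''$ outside these times. Finally, $\chi$ is constant up to $O(\sqrt h)$ on $\supp\varphi$, so $|\la u(t),\varphi\ra|\gtrsim\delta^C$. \qed

\section{Propagation of packets over logarithmic times}\label{s3}
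This section is devoted to the following estimate.
\begin{prop}\label{decay}
There is $c>0$ such that for all packets $\varphi,\varphi'$ and $1\le|t|\le c|\log h|$,
\[
|\la U(t)\Psi_h\varphi,\varphi'\ra|\lesssim\omega(|t|)+h^c .
\]
Here $\omega(t)=t^{-1/2}$ in general, and $\omega(t)=e^{-ct}$ if the horizon is finite.
\end{prop}

\subsection{Preliminaries. Dispersing families of rays}
All rays have speed in $[\alpha,\beta]$. Fix $t_0<1/4$ so small that a ball of radius $10\beta t_0$ embeds in the torus and meets at most one obstacle. The position on a billiard ray depends continuously on the initial data, also at tangencies. Hence there are $0<c_0<\beta t_0$ and $\varepsilon_0>0$ with the following property: for any set of initial data of diameter at most $\varepsilon_0$, there is $t_1\in[t_0,2t_0]$ at which all the rays are at distance $\ge3c_0$ from $\partial\Omega$. Put $C_0=\beta/c_0$.

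Two rays $X,X'$ with velocities $v,v'$ \emph{diverge} at a given time if $(X-X')\cdot(v-v')\ge0$. In free flight divergence persists, the distance increases, and after a further time $s$ one has $|v-v'|\le|X-X'|/s$.

\begin{lemma}\label{pairs}
Suppose that two rays diverge at time $0$ and then reflect on the same obstacle. After both reflections they diverge, and their distance is at least the initial one.
\end{lemma}
\begin{proof}
Let the reflections occur at $(t_c,p)$ and $(t_c+\tau,p')$, with $\tau\ge0$. Write the outgoing velocities as $v_+=v+a\nu$ and $v'_+=v'+a'\nu'$, with $a,a'\ge0$. Convexity gives $w\cdot\nu\le0\le w\cdot\nu'$ for $w=p'-p$. Let $F$ and $F_+$ be half the squared distance between the incoming lines and between the outgoing lines. Since $|v_+|=|v|$ and $|v'_+|=|v'|$, expanding gives
\begin{align*}
\dot F_+(t_c+\tau)-\dot F(t_c)&=a'w\cdot\nu'-aw\cdot\nu+\tfrac\tau2(|v-v'|^2+|v_+-v_+'|^2)\ge0,\\
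F_+(t_c+\tau)-F(t_c)&=\tau\dot F(t_c)+\tfrac{\tau^2}2|v-v'|^2-\tau a\,w\cdot\nu\ge0.\qedhere
\end{align*}
\end{proof}

Next consider a family of lines $x+tv(x)$ such that the line $x=0$ hits $\Sigma$ at time $0$, with $\theta=-v\cdot\nu>0$. Let $X(s,x)$ denote the reflected rays, prolonged as straight lines. Let $\sR$ be the reflection in the tangent plane at $0$, let $P\xi=\xi+(\xi\cdot\nu)v/\theta$ be the projection onto that plane along $v$, and put
\[
Q=2\theta P^T\mathcal KP .
\]

\begin{lemma}\label{dist}
Assume that $H=Dv(0)=\lambda I+H_1$, where $\lambda\ge0$ and $H_1\ge0$ is symmetric and bounded. Let $0\le s\lesssim1$.
\begin{enumerate}
\item One has $Q\ge0$, $Qv=0$, $\operatorname{tr}Q\simeq1/\theta$, and
\[
DX(s,0)=\sR(I+s(H+Q)),\qquad s\,|(I+s(H+Q))^{-1}\nu|\lesssim\theta .
\]
\item If $\ell\lesssim\theta^2$, $\lambda\lesssim\theta/\ell$ and $|D^kv(0)|\lesssim\ell^{1-k}$ for $k=2,3$, then
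\[
|D^kX(0,0)|+|DX(s,0)^{-1}D^kX(s,0)|\lesssim\ell^{1-k},\qquad k=2,3 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
A variation $\xi$ of $x$ moves the point of impact by $P\xi$ and the normal by $\mathcal KP\xi$. Differentiating $v_+=v-2(v\cdot\nu)\nu$ gives the formula for $DX$. If $v'$ is the tangential part of $v$, then
\[
\theta Q\nu=2(\mathcal Kv'\cdot v')\nu+2\theta\mathcal Kv' .
\]
For $\theta\le\alpha/2$ this gives $\operatorname{tr}Q\simeq1/\theta$, and $\nu=c\theta Q\nu+O(\theta)$ with $c\simeq1$. The last bound in (1) follows because $s(I+s(H+Q))^{-1}Q$ is bounded. For $\theta\ge\alpha/2$ both statements are immediate.

For (2) put $x=\ell Y$, and write $O(1)$ for functions whose $Y$-derivatives of order at most $3$ are bounded at $Y=0$. Then $v=v(0)+\theta V$ with $V=O(1)$. With $t=\ell\tau/\theta$ and $\nu_0=\nu(0)$,
\[
\ell^{-1}d(x+tv)=-\tau+\nu_0\cdot(Y+\tau V)+(\text{terms of order $\ge2$ in }(\tau,Y)).
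\]
The last terms have bounded derivatives because $\ell\lesssim\theta^2$. The implicit function theorem shows that the collision time is $t_c=(\ell/\theta)O(1)$. Hence the normal at the collision satisfies $\nu-\nu_0=(\ell/\theta)O(1)$, and $v\cdot\nu=\theta\,O(1)$. Therefore
\begin{align*}
X(0,x)&=x+2t_c(v\cdot\nu)\nu=\ell\,O(1),\\
v_+-\sR v&=-2(v\cdot\nu)(\nu-\nu_0)-2\big(v\cdot(\nu-\nu_0)\big)\nu_0=\ell\,O(1)+(\ell/\theta)O(1)\nu_0 .
\end{align*}
Also $D_Y^kv=O(\ell)$ for $k=2,3$. Since $X(s,x)=X(0,x)+sv_+$, part (1) finishes the proof.
\end{proof}

We build approximate solutions in the coordinates given by the rays. Let $X(t,x)$ be an injective family of lines with velocity $\nabla\Phi$, where $\partial_t\Phi+|\nabla\Phi|^2/2=0$. Put $J=|\det DX|$ and $g=(DX^TDX)^{-1}$, and define an $L^2$ isometry by
\[
(\mathcal GA)(t,X(t,x))=e^{i\Phi/h}J^{-1/2}A(t,x).
\]
If $|DX^{-1}D^kX|\lesssim\lambda^{1-k}$ for $k=2,3$, a change of variables gives
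\begin{equation}\label{wkb}
\Big(\partial_t-\frac{ih}2\Delta\Big)\mathcal GA=\mathcal G\Big(\partial_tA-\frac{ih}2\,g:\nabla^2A+O(h|g|)\Big(\frac{|\nabla A|}\lambda+\frac{|A|}{\lambda^2}\Big)\Big).
\end{equation}
When rays reflect transversally, we use the same formula on the reflected rays, with a minus sign. The phase, $J$ and $A$ are continuous along each ray, so the sum of the incoming and reflected sheets vanishes on $\Sigma$. By Duhamel's formula, its distance to the true solution is bounded by the initial error plus the $L^1_tL^2_x$ norm of \eqref{wkb}.

\subsection{Wave fronts and the glancing region}
\begin{dfn}
A \emph{front of scale $\sigma$} is a function $ae^{i\Phi/h}$ with the following properties. The real phase $\Phi$ is defined on an open set $O\subset\Omega$ of diameter at most $\varepsilon_0/(1+C_0)$, which contains the $\sigma$-neighbourhood of $\supp a$. On $O$, the field $v=\nabla\Phi$ satisfies $\alpha\le|v|\le\beta$ and
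\[
(x-x')\cdot(v(x)-v(x'))\ge0,\qquad|v(x)-v(x')|\le C_0|x-x'|,\qquad|D^kv|\le\sigma^{1-k}\quad(k=2,3).
\]
Its \emph{clearance} is $\dist(O,\partial\Omega)$.
\end{dfn}
A front of scale $\sigma$ is also a front of any smaller scale. The amplitude may be rough at the Fresnel scale $\sqrt h$, so diffraction has to be kept in the construction below.

\begin{lemma}\label{step}
Let $0<\epsilon<1/10$, let $K=h^{-\delta}$ with $\delta>0$ small depending on $\epsilon$, and put $\rho_1=\sqrt hK^7$. Let $f=ae^{i\Phi/h}$ be a front of scale $\sigma\in[h^{1/2-\epsilon},h^{2/5}]$ and clearance at least $1/K$, with $\|a\|_{(1/4)}\le1$. There are $t_1\in[t_0,2t_0]$ and at most $C$ fronts $f_i=a_ie^{i\Phi_i/h}$, of scale $\sigma/C$ and clearance at least $c_0$, such that
\begin{gather*}
\Big\|U(t_1)f-\sum f_i\Big\|\le CK^{-1/4},\qquad\|a_i\|_{(1/4)}\le C,\\
m_{\rho_1}(a_i)+\sup_{0\le t\le t_1}m(U(t)f)\le C\big(m_{\rho_1}(a)+K^{-1/4}\big).
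\end{gather*}
The constant $C$ is independent of $h$, $\sigma$ and $f$.
\end{lemma}
\begin{proof}
Choose $t_1$ as in the previous subsection for the rays issued from $O$. They meet at most one obstacle $\Theta$. Put
\[
\ell=\sqrt h/K,\qquad s_0=K^{-5},\qquad\rho=(\sqrt h\,\sigma)^{1/2}.
\]
Then $\rho/\sigma=\sqrt h/\rho\le h^{\epsilon/2}$. Errors of size $h^{\epsilon/2}K^C$ will be called negligible.

\emph{Step 1: the rays.} Let $b(x)=\min_{0\le t\le t_1}d(x+tv(x))$, a Lipschitz function. Where $|b|\lesssim\sigma$, the minimum is interior and nondegenerate, by the clearance at times $0$ and $t_1$. There $\nabla b=(I+tDv)\nu$, so $|\nabla b|\simeq1$ and $|D^2b|\lesssim1/\sigma$. A ray with $b<0$ reflects, and $\theta^2\gtrsim|b|$ by strict convexity.

The lines with $b>-C\sigma$, taken at time $t_1$, satisfy the conditions on a front with $\sigma$ replaced by $\sigma/C$, apart from the bound on the diameter. Their clearance is at least $c_0$.

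Parametrize the reflected rays by their collisions $z=(t_c,p)\in\R\times\Sigma$. As functions of $z$, the initial point $x$, the velocity $v_+$ and the position $y=p+(t_1-t_c)v_+$ have $k$-th derivatives $O(\sigma^{1-k})$, $1\le k\le3$.

The map $z\mapsto y$ has a bounded inverse differential. Indeed, a tangent vector $(\tau,w)$ corresponds to the variation $\xi=w-\tau v$ at time $t_c$, and $\delta y=\sR(I+s(H+Q))\xi$ with $s=t_1-t_c\ge1/C_0$. Lemma \ref{dist}(1) gives $|\xi|\le|\delta y|$ and $\theta|\tau|=|\xi\cdot\nu|\lesssim\theta|\delta y|$.

Together with Lemma \ref{pairs}, this shows that $v_+(y)$ also satisfies the conditions on a front of scale $\sigma/C$, apart from the diameter. Its domain contains a $c\sigma$-ball about every $y$ for which $\theta\ge\sigma$ and $\dist(x,\partial O)\ge\sigma/2$.

The Jacobian of $z\mapsto x$ is $\theta$ times a nonvanishing factor that is regular at scale $\sigma$. Hence $J=|\det\partial y/\partial x|\simeq1/\theta$, and $|D_y^k\log J|\lesssim\sigma^{-k}$ for $k=1,2$ where $\theta\ge\sigma$. Define
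\[
(\mathcal Tc)(y)=J^{-1/2}c(x).
\]
After multiplication by a cutoff in $\theta/\sigma$, the map $\mathcal T$ is bounded for the norms $\|\cdot\|_{(k)}$, $k=0,1,2$, and by interpolation for $\|\cdot\|_{(1/4)}$. The cutoff will equal $1$ on our amplitudes, since $\sqrt\ell\gg\sigma$.

\emph{Step 2: the amplitudes.} Mollify $a$ at scale $\ell$, which costs $O(K^{-1/4})$. Split the result as $\sum a^j$, by a partition of unity subordinate to boundedly overlapping balls $B(x_j,\rho)$. Then
\[
\sum\|a^j\|_{(1/4)}^2\lesssim1,\qquad\sum\|a^j\|_{(k)}^2\lesssim K^{2k}\quad(k=0,1,2).
\]
Let $\chi_j'$ equal $1$ on $B(x_j,2\rho)$ with support in $B(x_j,3\rho)$. Let $\chi_j''$ equal $1$ on $B(x_j,3\rho)$ with support in $B(x_j,4\rho)$. Fix $C_1$ so that $b$ oscillates by less than $C_1\rho/2$ on these balls.

If $b(x_j)\le C_1\rho$, let $t^j$ be the time at which the line from $x_j$ hits $\Theta$, or comes closest to it if it does not hit. Define the \emph{window} $W_j=[t^j-s_0,t^j+s_0]\subset(0,t_1)$. All collisions of rays issued within $O(\rho)$ of $x_j$ occur within time $O(\sqrt\rho)\ll s_0$ of $t^j$. If $|b(x_j)|\le C_1\rho$, the corresponding lines lie outside $\Theta$ for $t\notin W_j$. If $b(x_j)>C_1\rho$, take $t^j=0$ and $W_j=\emptyset$.

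We freeze the coefficients at $x_j$ and switch diffraction off during the window. With $g$ computed for the free lines, set
\[
E_j(t,t')=\exp\Big(\frac{ih}2\int_{t'}^t1_{s\notin W_j}\,g(s,x_j):\nabla^2\,ds\Big).
\]
A multiplier $E=\exp(\frac{ih}2G:\nabla^2)$ preserves all Sobolev norms. Commuting it with a cutoff gives, for $\lambda\ge\sqrt h$,
\begin{equation}\label{loc}
\|Ec\|_{L^2(B(x,\lambda))}\le\|c\|_{L^2(B(x,2\lambda))}+C|G|\frac{\sqrt h}\lambda\|c\|_{(1)},
\end{equation}
and the analogous bound for complements of balls.

Let $\chi$ be a smooth increasing function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define
\[
c_j^\pm=\chi(\pm b/\ell)\,\chi_j'\,E_j(t^j,0)a^j,\qquad A_j^\pm(t)=\chi_j''E_j(t,t^j)c_j^\pm .
\]
Where the first cutoff is not constant, $b$ is a bi-Lipschitz coordinate on the ball. That cutoff is an average of indicators of sets $\{\pm b>\lambda\}$. So the $c_j^\pm$ satisfy the same bounds as the $a^j$. By \eqref{sob} and \eqref{loc},
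\[
\Big\|a-\sum_j\big(A_j^+(0)+A_j^-(0)\big)\Big\|\lesssim K^{-1/4}.
\]

We carry $A_j^+$ on the free lines for $0\le t\le t_1$. This wave does not touch $\Theta$, because it is supported in $\{b\ge\ell\}$ during the window. We carry $A_j^-$ on the billiard rays until the end of the window. During the window it equals $c_j^-$, and $\theta^2\gtrsim\ell$ on its support.

After the window we label the reflected rays by $y$. In these coordinates $X(t,y)=y-(t_1-t)v_+(y)$ and $|DX^{-1}|\lesssim1/(t-t_c)\lesssim1/s_0$. Split $\mathcal Tc_j^-$ by a partition of unity at scale $\rho$ in $y$. Starting from time $t^j+s_0$, evolve each piece by the multiplier with $g$ frozen at its centre, and cut it off at scale $\rho$ as before. These multipliers have $|G|\lesssim1/s_0$.

\emph{Step 3: the errors.} Outside the windows, the terms of \eqref{wkb} due to freezing, to the cutoffs and to lower order derivatives are $O(K^C(\rho/\sigma+\sqrt h/\rho))$, hence negligible.

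Inside the windows we apply \eqref{wkb} with $\lambda=\ell$. On the reflected sheet this is allowed by Lemma \ref{dist}(2), and $|g|\lesssim1$. The error of the $j$-th piece is then $O(\|c_j^\pm\|_{(2)}+K\|c_j^\pm\|_{(1)}+K^2\|c_j^\pm\|)$, during a time $2s_0$.

At each time, the pieces on either sheet have boundedly overlapping supports. This is because $x\mapsto X(t,x)$ increases distances on each sheet, by Lemma \ref{pairs}. The windows therefore contribute $O(K^2s_0^{1/2})=O(K^{-1/2})$ in $L^2_{t,x}$. Thus the approximate solution is within $O(K^{-1/4})$ of $U(t)f$ on $[0,t_1]$.

\emph{Step 4: conclusion.} At time $t_1$ we have a transmitted and a reflected sheet. A fixed partition of unity splits them into boundedly many fronts. The bound on $\|a_i\|_{(1/4)}$ follows from the bounds on $c_j^\pm$ and $\mathcal T$ and from the bounded overlap.

The maps $x\mapsto X(t,x)$ increase distances. Each multiplier increases $m_{\rho_1}$ by at most a constant factor and an additive $O(K^{-1})$, by \eqref{loc}. This bounds $m_{\rho_1}(a_i)$. It also bounds $m(U(t)f)$, once we note that after the window the preimage of a $\sqrt h$-ball has diameter $O(\sqrt h/s_0)\le\rho_1$ in the variable $y$.
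\end{proof}

\begin{rmq}\label{graze}
Suppose that there is a single ball $B(x_j,\rho)$, and that $\theta\lesssim\theta_1$ for its reflected rays. Then $J\gtrsim1/\theta_1$, so \eqref{sob} gives $m_{\rho_1}(\mathcal Tc_j^-)\lesssim\theta_1^{1/4n}K^2$. After the window, the reflected sheet therefore satisfies $m\lesssim\theta_1^{1/4n}K^2+K^{-1}$.
\end{rmq}

\begin{prop}\label{spread}
For every $\epsilon>0$ there is $\delta'>0$ with the following property. Let $f=ae^{i\Phi/h}$ be a front of scale $h^{1/2-\epsilon}$ and clearance at least $h^{\delta'}$, with $\|a\|_{(1/4)}\lesssim h^{-\delta'}$ and $m(a)\lesssim h^\epsilon$. Then
\[
m(U(t)f)\lesssim h^{\delta'}\qquad\text{for }0\le t\le\delta'|\log h| .
\]
\end{prop}
\begin{proof}
We may assume $\epsilon<1/10$. Use Lemma \ref{step} with $\epsilon/2$, and with $K$ so small that $m_{\rho_1}(a)\lesssim K^{7n/2}h^\epsilon\le K^{-1/4}$. Apply it repeatedly to each new front, and propagate the errors by unitarity. After $k$ steps there are at most $C^k$ fronts, of scale at least $C^{-k}h^{1/2-\epsilon}$. Their local masses and the accumulated error are $O(C^kK^{-1/4}h^{-\delta'})$. Since $k\le1+t/t_0$, it suffices to take $\delta'$ small.
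\end{proof}

\subsection{Packets of size much smaller than $\sqrt h$}
\begin{prop}\label{small}
For $0<\delta_0\le1/100$ there is $c>0$ such that every packet of size $R\le h^{1/2+\delta_0}$ satisfies $m(U(t)\Psi_h\varphi)\lesssim h^c$ for $1\le t\le c|\log h|$.
\end{prop}
\begin{proof}
We show that at some time less than $1$ the solution is, up to $O(h^c)$, a sum of boundedly many fronts. These will have scale $h^{1/2-c}$ and clearance $\gtrsim1$, and will satisfy $\|a\|\lesssim1$ and $\|\sqrt h\nabla a\|\lesssim h^c$. Then \eqref{sob} and Proposition \ref{spread} conclude the proof.

Let $A$ be the normalized semi-classical Fourier transform of $\varphi_1=\Psi(-h^2\Delta)\varphi$, with the origin placed at $x_0$. If $R<h$, replace $R$ by $h$ and $\xi_0$ by $0$ in what follows. With $\mu=h/R$, the function $A$ is supported in $\{3\alpha\le|\xi|\le\beta/3\}$, and
\[
|\partial^kA|\lesssim\mu^{-n/2-k}\la(\xi-\xi_0)/\mu\ra^{-N}\quad\text{for all }k,N .
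\]
Put $\Lambda=h^{-\delta_0/10}$, $t_*=\Lambda^3R^2/h$ and $R_*=\Lambda^5R\le h^{1/2+\delta_0/2}$. For $0\le t\le t_*$, the wave $U_0(t)\varphi_1$ is $O(h^\infty)$ outside $B(x_0+t\xi_0,R_*)$. We distinguish two cases.

\emph{Case 1: $x_0+t\xi_0$ comes within $2R_*$ of $\partial\Omega$ for some $t\in[0,t_*]$.} Until the first such time, the solution agrees with the free one up to $O(h^\infty)$. Taking that time as the new origin, we have a spectrally localized solution $u$ with $u(0)=O(h^\infty)$ outside $B(p,4R_*)$, for some $p\in\Sigma$. For $0\le t\le t_0$ it meets no other obstacle. Modulo $O(h^\infty)$, the pseudo-conformal identity reads
\[
\frac d{dt}\|(x-p+ith\nabla)u\|^2=-th^2\int_\Sigma(x-p)\cdot\nu\,|\partial_\nu u|^2\le0 .
\]
Hence $u=ae^{i|x-p|^2/2ht}$ with $\|th\nabla a\|\lesssim R_*$. It remains to localize $a(t_0)$ in the variable $\xi=(x-p)/t$.

The region $|\xi|\ge\beta/2$ is excluded by the finite speed of propagation. If $\chi(\xi)$ is supported in $|\xi|\le2\alpha$, then at time $t_0$ we have $\|h\nabla(\chi u)\|\le2\alpha\|\chi u\|+O(R_*)$. Also $\|h\nabla(\chi u)\|\ge3\alpha\|\chi u\|-O(h)$, since $\chi$ commutes with smooth spectral cutoffs up to $O(h)$. So $\|\chi u\|\lesssim R_*$.

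Finally let $\chi(\xi)$ be supported in $\xi\cdot\nu(p)\le-c$. The continuity equation gives $|\frac d{dt}\int\chi|u|^2|\lesssim R_*/t^2$. At $t=h^{1/4}$ the integral is $O(h^\infty)$, because $(x-p)\cdot\nu(p)\ge-C|x-p|^2$ in $\Omega$. It is therefore $O(h^{1/4})$ at $t_0$. For $c$ small, the region that remains is at distance $\gtrsim1$ from $\partial\Omega$, and $u(t_0)$ has the required form.

\emph{Case 2: the line stays at distance more than $2R_*$ from $\partial\Omega$.} We may assume $x_0\in\Omega$. The explicit free kernel shows that $U(t_*)\Psi_h\varphi=c\,\mathcal GA+O(\Lambda^{-3})$, with $|c|=1$, for the rays $X=x_0+t\xi$. Cut $A$ off to $|\xi-\xi_0|\le\Lambda\mu$; these rays have not yet reflected. Split it into boundedly many pieces of diameter less than $\varepsilon_0$, and choose $t_1$ for each piece.

The velocities whose half-lines meet the relevant obstacle form a convex cone $\Gamma$. Put $\sigma=\mu/\Lambda\ge h^{1/2-0.9\delta_0}$. Multiply $A$ by a cutoff, smooth at scale $\sigma$, which removes the $\sigma$-neighbourhood of $\partial\Gamma$. Since $\Gamma$ is convex, this costs $O(\Lambda^{-1/2})$.

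Consider a ray with $B(\xi,\sigma/2)\subset\Gamma$, hitting $\Sigma$ at $(L,p)$. The half-line with velocity $\xi+\sigma\nu/3$ also meets $\Theta$, and $\Theta\subset\{(x-p)\cdot\nu\le-c|x-p|^2\}$. For $\theta\le\alpha/2$ this means that $\sigma(L+s)/3\le\theta s-c's^2$ for some $s>0$. Hence, in all cases,
\[
\sigma\lesssim\theta,\qquad L\sigma\lesssim\theta^2 .
\]
So Lemma \ref{dist} applies with $\lambda=1/L$ and $\ell=L\sigma$. In the variable $\xi$ it gives $|DX^{-1}|\le1/t$ and $|DX^{-1}D^kX|\lesssim\sigma^{1-k}$. Keep the amplitude constant along the rays. By \eqref{wkb}, the error up to time $t_1$ is
\[
O\Big(\int_{t_*}^{t_1}\frac{h\,dt}{t^2\sigma^2}\Big)=O(\Lambda^{-1}).
\]

On the reflected sheet at time $t_1$, the inverse map $y\mapsto\xi$ has $k$-th derivatives $O(\sigma^{1-k})$. Lemma \ref{dist}(2) also gives $|D_\xi^kX(L,\cdot)|\lesssim L\sigma^{1-k}$. Since $v_+=(y-X(L,\xi))/(t_1-L)$, we get $|D_y^kv_+|\lesssim\sigma^{1-k}$. With Lemma \ref{pairs}, both sheets are sums of boundedly many fronts of scale $\sigma/C$, and $\|\nabla a\|\lesssim1/\sigma$.
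\end{proof}

\subsection{Packets of size close to $\sqrt h$. The knife-edge model}
Take $\sigma=h^{2/5}$, so that $\rho=h^{9/20}$ in Lemma \ref{step}. Given $(x_0,\xi_0)$, define a path $\gamma(t)$ and an evolution $V(t)$ on $L^2(\R^n)$ as follows. Between the events listed below, $\gamma$ is straight and $V$ evolves by $U_0$.
\begin{itemize}
\item \emph{Cut.} Suppose that the minimum of $d$ along the line lies in $[-C_1\rho,C_1\rho]$. The path goes straight on. When the minimum is reached, we multiply by the indicator of $\{(x-p)\cdot\nu(p)>0\}$, where $p\in\Sigma$ is the point nearest to $\gamma$. Note that $\nu(p)\perp\dot\gamma$.
\item \emph{Reflection.} Suppose that the line enters an obstacle more deeply, at $p$. The path reflects, and $f$ is replaced by $f_+$, where $f_+(p+\sR z)=-e^{iQz\cdot z/2h}f(p+z)$.
\end{itemize}
Consecutive events are separated by a time $\gtrsim1$.

For $\lambda\ge0$ define $D(t)$ by $D(0)=I$, $\dot D(0)=\lambda I$, $\ddot D=0$ between reflections, and $(D,\dot D)\mapsto(\sR D,\sR(\dot D+QD))$ at a reflection. Then $H=\dot DD^{-1}$ is symmetric and $H\ge\lambda/(1+\lambda t)$. In particular the singular values of $D$ are at least $1+\lambda t$. For the affine rays $X=\gamma(t)+D(t)x$, formula \eqref{wkb} has no remainder. Thus
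\begin{equation}\label{model}
V(t)f=\pm\mathcal GA(t),
\end{equation}
where $A$ evolves by the unitary multipliers $\exp(\frac{ih}2\int(D^TD)^{-1}:\nabla^2\,dt)$ and, at the cuts, by indicators of half-spaces.

\begin{prop}\label{knife}
The following holds for all sufficiently small $\delta_0>0$. Let $x_0\in\Omega$ with $\dist(x_0,\partial\Omega)\ge h^{4\delta_0}$, and let $2\alpha\le|\xi_0|\le\beta/2$. Let $f=a(x-x_0)e^{ix\cdot\xi_0/h}$ be supported in $B(x_0,\rho)$, with
\[
N(a):=\|a\|_{(1/4)}+\|\la x/\sqrt h\ra^{1/4}a\|\lesssim h^{-\delta_0}.
\]
Let $\Omega'=\{x\in\Omega:\dist(x,\partial\Omega)\ge h^{5\delta_0}\}$. Then for $0\le t\le\delta_0|\log h|$ there is $\iota(t)\in\{0,1\}$ such that
\[
m\big(1_{\Omega'}(U(t)f-\iota(t)V(t)f)\big)\lesssim h^{\delta_0}.
\]
Here $V(t)f$ is restricted to a fixed small ball about $\gamma(t)$. If $\gamma$ has no reflection, then $\iota=1$.
\end{prop}
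\begin{proof}
We choose a small absolute constant $\epsilon$, then $K=h^{-\delta}$ with $\delta\ll\epsilon$, and last $\delta_0\ll\delta$. Use \eqref{model} with $\lambda=0$. Each unit of time multiplies $N(A)$ by at most a constant, so $N(A(t))\lesssim h^{-C\delta_0}$.

We proceed by time steps of length $t_1\in[t_0,2t_0]$, as in Lemma \ref{step}. Suppose that $|\det D|\le h^{-\epsilon}$ at the start of a step. Then $|D|\le h^{-\epsilon}$ and $0\le H\le C_0$. Up to an error $(h^{1/2-\epsilon}/\rho)^{1/4}N(A)$, the model is a front with quadratic phase supported in one ball $B(\gamma,\rho/2)$. We evolve this front by $U$. There are three cases, according to the value of $b$ at the centre.

\emph{(i) $b\ge-C_1\rho$.} Use the construction of Lemma \ref{step} with this single ball. If $b>C_1\rho$, it reproduces the model up to $O(K^{-1/4})N(A)$. Otherwise, $b$ agrees on the ball with the affine function defining the cut, up to $O(\rho^2)\ll\ell$. So $\chi(b/\ell)$ differs from the indicator only on a slab of width $O(\ell)$, which costs $O(K^{-1/4})N(A)$ by \eqref{sob}. Switching diffraction off in the window costs $O(s_0K^2)N(A)$. Hence the transmitted sheet agrees with the model up to $O(K^{-1/4})N(A)$.

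The reflected sheet has $\theta\lesssim\sqrt\rho$. By Remark \ref{graze}, after the window it satisfies $m\lesssim h^{\delta/2}$. At the end of the step we hand it over to Proposition \ref{spread}.

\emph{(ii) $b<-C_1\rho$ and $\theta<h^\epsilon$.} There is only a reflected sheet, and we treat it in the same way. From the window on we put $\iota=0$.

\emph{(iii) $b<-C_1\rho$ and $\theta\ge h^\epsilon$.} On the ball, the incoming and reflected families have derivatives $O(h^{-C\epsilon})$. The matrix $g$ is continuous along each ray and differs by $O(h^{-C\epsilon}\rho)$ from its value on the central ray. Carry the amplitude of the model, mollified at scale $\ell$ and cut off at scale $\rho$, on the true billiard rays. The error in \eqref{wkb} is $O(h^{-C\epsilon}K^C\sqrt h/\rho)N(A)$.

Replacing the rays by their affine approximation, and the phase by its quadratic one, costs $O(h^{-C\epsilon}(\rho+\rho^2/\ell+\rho^3/h))N(A)$. By Lemma \ref{dist}(1) the result is the model, except within time $s_0$ of the collision. For small $\epsilon$ and $\delta$, the total error is again $O(K^{-1/4})N(A)$.

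In all three cases, during a window the waves concerned lie within $O(s_0)$ of $\partial\Omega$, and so outside $\Omega'$.

Suppose now that $|\det D|>h^{-\epsilon}$ at the end of a step. This happens only after a reflection, and then $|D|\lesssim h^{-2\epsilon}$. Up to a small error the model is still a front, and by \eqref{sob} it satisfies $m\lesssim h^{\epsilon/4n}N(A)$. We hand it over to Proposition \ref{spread} as well, and put $\iota=0$ from then on.

There are $O(|\log h|)$ steps. The errors propagate by unitarity and add up to $O(K^{-1/4}h^{-C\delta_0})$. Proposition \ref{spread} is used with a parameter depending only on $\epsilon$ and $\delta$. Taking $\delta_0$ small finishes the proof.
\end{proof}

\begin{lemma}\label{modeldecay}
For a packet $\varphi$ and $t\ge1$, one has $m(V(t)\varphi)\lesssim\omega(t)$.
\end{lemma}
\begin{proof}
The cuts are parallel to $\dot\gamma$, and $Q\dot\gamma=0$. In a frame moving and reflecting with $\gamma$, the operator $V(t)$ is therefore the tensor product of the one-dimensional free flow along $\dot\gamma$ with a contraction in the transverse variables. The one-dimensional dispersive estimate gives
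\[
m(V(t)\varphi)\lesssim h^{1/4}(ht)^{-1/2}R^{1/2}\le t^{-1/2}.
\]

Assume now that the horizon is finite. By compactness, every sufficiently long segment enters an obstacle to a depth $\gtrsim1$. So $\gamma$ has at least $ct-C$ reflections in $[0,t]$. Use \eqref{model} with $\lambda=h/R^2\ge1$. Then $A(0,x)$ is a unimodular constant times $R^{-n/2}\varphi_0(x/R)e^{-i|x|^2/2R^2}$, so $\|A(0)\|_{\dot H^s}\lesssim R^{-s}$.

We have $|\det D(1)|\ge\lambda^n$. The flight after each later reflection multiplies $|\det D|$ by at least $1+c\operatorname{tr}Q\ge1+c'$. Hence $|\det D(t)|\gtrsim\lambda^ne^{ct}$.

Let $\Pi$ be the indicator of a half-space and $\Pi_z=|D_x|^z\,\Pi\,|D_x|^{-z}$, where $D_x=-i\nabla$. This family is analytic and bounded on $L^2$ for $|\re z|\le1/4$. So $\|\Pi_s-\Pi\|\le Cs$ for $0\le s\le1/8$. Each $\Pi_s$ is idempotent and $\Pi$ is self-adjoint, whence
\[
\|\Pi\|_{\dot H^s\to\dot H^s}^2=\|\Pi_s\|^2=1+\|\Pi_s-\Pi_s^*\|^2\le1+Cs^2 .
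\]
The multipliers preserve the $\dot H^s$ norm, and there are $O(t)$ cuts. Thus $\|A(t)\|_{\dot H^s}\lesssim e^{Cs^2t}R^{-s}$. The preimage of a $\sqrt h$-ball has volume $O(h^{n/2}/|\det D|)$, so \eqref{sob} gives
\[
m(V(t)\varphi)\lesssim\Big(\frac{\sqrt h}{\lambda R}\Big)^se^{-cst/n+Cs^2t}\le e^{-cst/n+Cs^2t}.
\]
It remains to fix $s$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decay}]
Fix $\delta_0\le1/100$ as in Proposition \ref{knife}. Taking adjoints and complex conjugates, we may assume that $t>0$ and that $\varphi$ is the smaller packet. If its size is at most $h^{1/2+\delta_0}$, apply Proposition \ref{small}. Otherwise Definition \ref{packet} shows that $\varphi$ satisfies the hypotheses of Proposition \ref{knife}, and that $\supp\varphi'\subset\Omega'$. Since $\Psi_h\varphi=\Psi(|\xi_0|^2)\varphi+O(h/R)$, Lemma \ref{modeldecay} concludes.
\end{proof}

\section{Strichartz estimates on logarithmic time intervals}\label{s4}

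\subsection{Proof of Theorem \ref{main} and Corollary \ref{cor}}
By subdivision and unitarity it suffices to treat an interval $(0,T)$ with $1\le T\le c|\log h|$ and $c$ small. Let $I_k=[k,k+1]$ and
\[
T_k=h^{1/q}U(t)\Psi_h:\ L^2(S)\to L^q(I_k,L^r(S)).
\]
These operators are uniformly bounded by \cite{I}.

Let $F$ have norm $1$ in $L^{q'}(I_l,L^{r'})$, with $2\le|k-l|\le T$. For $t\in I_k$ and a packet $\varphi$,
\[
|\la U(t)\Psi_hT_l^*F,\varphi\ra|\le\|T_lU(-t)\Psi_h^*\varphi\|\lesssim\big(\omega(|k-l|-1)+h^c\big)^\vartheta .
\]
Here we used Proposition \ref{conc} on $I_l$, and Proposition \ref{decay} with $|\Psi|^2$ in place of $\Psi$. A second application of Proposition \ref{conc}, on $I_k$, gives
\[
\|T_kT_l^*\|\lesssim\omega(|k-l|-1)^{\vartheta^2}+h^{c'} .
\]
By Young's inequality, the matrix $(T_kT_l^*)$ maps $\ell^{q'}$ to $\ell^q$ with norm at most
\[
C\Big(1+\sum_{1\le k\le T}\omega(k)^{q\vartheta^2/2}\Big)^{2/q}.
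\]
This is $O(1)$ for finite horizon. In general it is $O(T^{2(1-\kappa)/q})$, with $\kappa=\min(q\vartheta^2/4,1/2)$. The $TT^*$ argument, applied with a cutoff equal to $1$ on $\supp\Psi$, proves Theorem \ref{main}.

For the corollary, cover $(0,1)$ by $O(1/(h|\log h|))$ intervals of length $h|\log h|$ and rescale. This gives
\[
\|e^{it\Delta_D}\Psi_hu_0\|_{L^q((0,1),L^r)}\lesssim h^{-1/q}|\log h|^{-\kappa/q}\|\Psi_hu_0\| .
\]
We sum over dyadic $h$ by Minkowski's inequality and the Littlewood--Paley inequality of \cite{IP}. The latter bounds the $L^r$ norm of a function, $2\le r<\infty$, by the $\ell^2$ sum of the $L^r$ norms of its dyadic spectral pieces. \qed

\subsection{A counterexample with infinite horizon}
We prove Theorem \ref{counter}. Let $a=\sqrt2/4$, $s=(x_1+x_2)/\sqrt2$ and $w=(x_1-x_2)/\sqrt2$. In the plane $x_3=\dots=x_n=0$, the balls centred on $w=0$ have $s\in4a\mathbb Z$. Those centred on $w=2a$ have $s\in2a+4a\mathbb Z$.

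Fix a large number $W$. Let $\gamma$ be the unit speed line on which $s=a+t$, $w=a$, $x_4=\dots=x_n=0$, and $x_3>0$ is given by
\[
\sqrt{a^2+x_3^2}-a=W\sqrt h .
\]
It passes alternately by the two rows of balls, at distance $W\sqrt h$, and it stays away from all the other balls. So it has no reflection, and has a cut at each time in $a+2a\mathbb Z$.

In the variables $(x-\gamma(t))/\sqrt h$, the model converges strongly as $h\to0$ to a tensor product. In $n-1$ variables the evolution is free. In the variable $z$ corresponding to $w$, it is $e^{it\partial_z^2/2}$, interrupted alternately by multiplication by $1_{z>-W}$ and by $1_{z<W}$.

Let $L=W^\eta$ and $T=W^{3-4\eta}$, with $\eta>0$ small. Put
\[
f_0(z)=W^{-1/2}\cos(\pi z/2W)\,\chi(z),
\]
where $\chi$ is smooth at scale $L$, equals $1$ for $|z|\le W+L$, and vanishes for $|z|\ge W+2L$. Let $f_0(t)$ be its interrupted evolution. We claim that
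\begin{equation}\label{guide}
|\la f_0(t),f_0\ra|\ge1/2\qquad\text{for }0\le t\le T .
\end{equation}

With $E=\pi^2/8W^2$ we have $(\partial_z^2/2+E)f_0=e_++e_-$. Here $e_\pm$ is smooth at scale $L$, supported in $W+L\le\pm z\le W+2L$, and $\|e_\pm\|=o(1)$. Between cuts, the derivative of $e^{iEt}\la f_0(t),f_0\ra$ is bounded by $\sum_\pm|\la f_0(t),e_\pm\ra|$.

For $t\ge4a$, $f_0(t)$ is the free evolution, over a time at most $4a$, of a function vanishing on $z>W$, minus the free evolution of at most one piece removed from $z<-W$. Over such times the free evolution of $e_+$ is $O(L^{-\infty})$ on $z\le W$. Hence $\la f_0(t),e_+\ra=O(L^{-\infty})$, and the same holds for $e_-$.

The pieces $l_k$ removed at the cuts satisfy $\sum\|l_k\|^2\le\|f_0\|^2=1+o(1)$. So the jumps add up to at most
\[
\sum_k\|l_k\|\,\|f_0\|_{L^2(|z|>W)}\lesssim T^{1/2}(L/W)^{3/2}=W^{-\eta/2}.
\]
This proves \eqref{guide} for large $W$.

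As initial data take $f_0(z)$ times a normalized bump of width $\sqrt T$ in the other rescaled variables, times $e^{ix\cdot\dot\gamma/h}$. Applying $\Psi_h$ multiplies this by $\Psi(1)$, up to $o(1)$ in $L^2$. By \eqref{guide} and Proposition \ref{knife}, for every $t\in[0,T]$ other than a cut time and for $h$ small, the solution has norm $\gtrsim1$ on a box of volume $O(h^{n/2}WT^{(n-1)/2})$. Since $1/2-1/r=2/nq$, H\"older's inequality and Fatou's lemma give
\[
\liminf_{h\to0}C(h,T)\gtrsim T^{1/q}\big(WT^{(n-1)/2}\big)^{-2/nq}=\big(\sqrt T/W\big)^{2/nq}.
\]
The exponent of $T$ on the right tends to $1/(3nq)$ as $\eta\to0$. \qed

\section{Appendix}
\subsection{Boundary traces near the glancing set}
\begin{prop}\label{trace}
The estimates \eqref{tr} hold.
\end{prop}
We use one external result, the restriction theorem for curved hypersurfaces (\cite{T}; for quasimodes see \cite{HT}). It states that if $(h^2\Delta+E)w=0$ in a ball $B$ containing $\Sigma$ in its interior, with $E\simeq1$, then
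\begin{equation}\label{sixth}
\|w\|_{L^2(\Sigma)}\lesssim h^{-1/6}\|w\|_{L^2(B)} .
\end{equation}
Covering a collar by translates of pieces of $\Sigma$, we also get
\begin{equation}\label{collar}
\|w\|^2_{L^2(|d|\le\lambda)}\lesssim\lambda h^{-1/3}\|w\|_{L^2(B)}^2\qquad\text{for small }\lambda .
\end{equation}

\begin{proof}[Proof of Proposition \ref{trace}]
\emph{Reduction.} Take the Fourier transform in time, so that $2ih\partial_t$ becomes a number $E\simeq1$. In this proof $r=d(x)$ is the normal coordinate. Cut off to a thin collar and multiply by the square root of the volume density. In both cases we obtain an $L^2(\Sigma)$-valued function $z(r)$ with
\begin{equation}\label{ode}
h^2z''+Bz=hG,\qquad B=B_0+rA(r),\qquad B_0=E+h^2\Delta_\Sigma .
\end{equation}
Here $A=-h^2\operatorname{div}_\Sigma(\mathcal K_r\nabla_\Sigma)$ with $\mathcal K_r=2\mathcal K+O(r)$, so that $A\ge k(E-B_0)$ for some $k>0$.

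For $y$ we have $r\ge0$ and $z(0)=0$, and we put $\cN=\|G\|+\|z\|_{H^2_h}$. For the free wave the collar is two-sided, and $\cN$ is the $L^2$ norm on a large ball, which dominates the same quantity. The square integral of $\cN$ in $E$ is $O(1)$ for $y$. It is $O(\|f'\|^2)$ for the free wave, by local smoothing.

Put $p=hz'$, $\varepsilon=h^{2/3}$ and $W=(B_0^2+\varepsilon^2)^{1/2}$. Differentiating $\|p\|^2+\la Bz,z\ra$ gives $\|p(0)\|\lesssim\cN$ in the Dirichlet case. This is the bound on $\|g\|$, and it disposes of large tangential frequencies. For the free wave those frequencies are $O(h^\infty)$. We may therefore apply a smooth, compactly supported cutoff in $-h^2\Delta_\Sigma$, and compress $A$ to a bounded spectral subspace. Then \eqref{ode} persists, $A$ and $A'$ are bounded, and
\[
\|[A,B_0]\|\lesssim h,\qquad\|[[A,B_0],B_0]\|\lesssim h^2 .
\]
By Fourier inversion, $[A,\phi(B_0)]=[A,B_0]\phi'(B_0)+O(h^2\|\widehat{\phi''}\|_{L^1})$. Consequently
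\begin{equation}\label{comm}
|\phi^{(j)}(b)|\le M(|b|+\varepsilon)^{1-j}\ \ (j=1,2,3)\quad\Longrightarrow\quad\|[A,\phi(B_0)]\|\lesssim hM .
\end{equation}

\emph{A weighted energy.} For $r\ge0$ let $F=(W+cr)^{-1/2}$, with $c>0$ small, and
\[
\mathcal E=\la Fp,p\ra+\re\la FBz,z\ra-h\re\la F'p,z\ra+\tfrac{h^2}2\la F''z,z\ra .
\]
Equation \eqref{ode} gives
\[
\mathcal E'=\re\la(2F'B+FB')z,z\ra+\tfrac{h^2}2\la F'''z,z\ra+\tfrac rh\re\la[A,F]z,p\ra+2\re\la G,Fp\ra-h\re\la F'G,z\ra .
\]
With $Y=(F^3W)^{1/2}$ we have $2F'B+FB'=Y^2A-cF^3B_0+rFA'$. By \eqref{comm}, $\|[Y,A]\|\lesssim h\varepsilon^{-5/4}\le1$. Also $Y^2B_0$ and $rF$ are bounded, $F^3|B_0|\le Y^2$, and $h^2|F'''|\lesssim c^3Y^2$. Since $A\ge k(E-B_0)$, the sum of the first two terms of $\mathcal E'$ is at least $-C\|z\|^2$ once $c$ is small.

Next, \eqref{comm} gives $\|F^{-1}[A,F]\|=\|[F^{-1},A]F\|\lesssim h/(\varepsilon+r)$, and $hF'$ is bounded. Hence
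\[
\mathcal E'\ge-C\big(\|z\|^2+\|G\|^2+\|Fp\|^2\big).
\]
Differentiating $h\re\la F^2p,z\ra$, and using that $F^2B$ and $hF^3$ are bounded, we get
\[
\int_0^\infty\|Fp\|^2dr\lesssim\cN^2+h\,|\la W^{-1}p(0),z(0)\ra| .
\]
Now integrate $\mathcal E'$ over $r\ge0$, and absorb the mixed boundary terms by the Cauchy--Schwarz inequality. We obtain
\begin{equation}\label{rellich}
\tfrac12\|W^{-1/4}p(0)\|^2+\la W^{-1/2}B_0z(0),z(0)\ra\le C\big(\cN^2+\varepsilon^{1/2}\|z(0)\|^2\big).
\end{equation}
When $z(0)=0$, integration in $E$ gives the bound on $\mathcal W^{-1/4}g$.

\emph{The free wave.} By \eqref{sixth}, $\varepsilon^{1/2}\|z(0)\|^2\lesssim\cN^2$. It remains to bound the negative part of the second term in \eqref{rellich}. For $s=2^j\varepsilon$, $j\ge0$, let $z_s=1_{[-2s,-s)}(B_0)z$ and $\lambda=h/\sqrt s$. On this spectral subspace the Green function of $h^2\partial_r^2+B_0$ is $O((h\sqrt s)^{-1}e^{-|r|/\lambda})$. Apply it to $hG-rAz$ and use \eqref{collar}:
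\[
s^{1/4}\|z_s(0)\|\lesssim\frac{s^{1/4}}{h\sqrt s}\big(h\lambda^{1/2}+\lambda^2h^{-1/6}\big)\cN=\big((h/s)^{1/2}+(\varepsilon/s)^{5/4}\big)\cN .
\]
This is square summable in $j$. So \eqref{rellich} gives $\|W^{1/4}z(0)\|\lesssim\cN$, and integration in $E$ completes the proof.
\end{proof}

\end{document}
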